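# Transcendental lattices and the topology of curves with abelian fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to homeomorphism the irreducible plane curves of degree at least 126 with simple singularities and abelian fundamental group. The set of singularities is a complete invariant unless the transcendental lattice of the double plane is definite, and in that case the homological type is one. The same method shows that, in each of Degtyarev's four exponentially large series of extremal elliptic surfaces, the ramification loci are eventually all homeomorphic.

## 1. Introduction

### 1.1. Principal results

Two curves $C,C'$ in a complex surface $\Sigma$ are called *homeomorphic* if the pairs $(\Sigma,C)$ and $(\Sigma,C')$ are. The *group* of $C$ is $\pi_1(\Sigma\smallsetminus C)$. Since Zariski, the group has been the main tool for telling apart curves with the same singularities. Shimada [23] found a second one, the transcendental lattice of the double covering, which can separate irreducible sextics even when their groups are abelian. We prove a converse: for curves of large degree with simple singularities and abelian group, this lattice and its gluing data are the only further invariant.

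Let $C\subset\mathbb P^2$ be a curve of even degree $m$ with simple singularities, and let $X$ be the minimal resolution of the double plane ramified at $C$. The *homological type* of $C$ is the lattice $H_2(X)$ together with the pull-back $h$ of a line and the set of classes of the exceptional curves. The orthogonal complement $\mathcal T_C$ of all these classes is the *transcendental lattice*. Its negative inertia index is $\frac34m^2-\frac32m+1-\mu(C)$, where $\mu$ is the total Milnor number. If this index vanishes, $C$ is called *maximizing*. By convention, curves of odd degree are not maximizing.

**1.1.1. Theorem.** *Let $C,C'\subset\mathbb P^2$ be irreducible curves of degree $m\ge126$ with abelian groups and the same set of singularities, all of them simple.*

1. *If the curves are not maximizing, they are homeomorphic.*
2. *If they are maximizing, they are homeomorphic if and only if their homological types are isomorphic.*

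**1.1.2. Corollary.** *An irreducible plane curve of degree $m\ge126$ with abelian group, whose singularities are nodes and ordinary cusps, is determined up to homeomorphism by $m$ and the numbers of its nodes and cusps.*

Both statements are proved in Subsection 5.3. A version for arbitrary singularities, under explicit inequalities, is Corollary 5.1.3.

Greuel, Lossen and Shustin [12] constructed families of cuspidal curves with abelian group that have components of different dimensions. Ren and Shustin [21] record as unknown whether curves from different components are homeomorphic; only the homotopy equivalence of their complements was known. By Corollary 1.1.2, they are homeomorphic in degrees $m\ge126$. For reducible curves with abelian group there are additional invariants, see [1].

### 1.2. Examples

Our starting point was [9], where Degtyarev considers the extremal elliptic surfaces with singular fibers
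$$
\begin{gathered}
\tilde{\mathbf A}_{10s-2}\oplus(2s+1)\tilde{\mathbf A}_0^*,\qquad
\tilde{\mathbf D}_{10s-2}\oplus 2s\,\tilde{\mathbf A}_0^*,\\
\tilde{\mathbf D}_{10s+3}\oplus\tilde{\mathbf D}_5\oplus2s\,\tilde{\mathbf A}_0^*,\qquad
\tilde{\mathbf A}_{10s-7}\oplus\tilde{\mathbf D}_5\oplus(2s-1)\tilde{\mathbf A}_0^*.
\end{gathered}
$$
Each is the resolution of a double covering of a Hirzebruch surface $\Sigma$, ramified at a trigonal curve $C$ and the exceptional section $E$. In every series the number of surfaces grows exponentially with $s$.

The question whether these surfaces and curves can be distinguished topologically was raised in [8], and answering it was the aim of [9]. It is shown there that the transcendental lattices and the groups depend only on the series and on $s$. On the other hand, no two of the surfaces are related by a fiberwise homeomorphism preserving the orientations of the base and the fibers [10]. For large $s$, we settle the question.

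**1.2.1. Theorem.** *Fix one of the four series and an integer $s\ge17$. Then all the pairs $(\Sigma,C\cup E)$ are homeomorphic.*

The proof is in Subsection 6.3. The bounds 126 and 17 come from estimates of signatures and are not claimed to be sharp. Our homeomorphisms are produced by Freedman's theory, so the following is left open.

**1.2.2. Problem.** Can the homeomorphisms in Theorems 1.1.1 and 1.2.1 be chosen smooth away from the singular points?

### 1.3. The method and earlier work

Both theorems follow from Theorem 4.1.2, which concerns replacing the part of a curve that lies in a 4-ball.

The closest earlier results are the uniqueness theorems for locally flat surfaces with cyclic group due to Lee and Wilczyński [16], Boyer [3], Hambleton and Kreck [13], Sunukjian [24], and Conway and Powell [6]. From Kreck [15] we take the principle that a Lagrangian complement yields an $s$-cobordism. Its reformulations in terms of isometries and of the union of two manifolds are close to [7] and [5]. The idea of treating one quotient of the group ring separately from the others comes from [13].

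The forms arising from singular curves are degenerate and have no hyperbolic summand, and at $t=-1$ they may be definite. We deal with this in two steps. Proposition 3.2.2 chooses the identification of the two surfaces to suit a given isometry of transcendental lattices. Proposition 4.2.1 extends the resulting solution from $t=\pm1$ to the whole group ring.

### 1.4. Contents of the paper

Section 2 collects the facts on forms, links and surgery used later. Section 3 reduces the problem to algebra, and Section 4 solves the algebraic problem and proves the main theorem. Plane curves are treated in Section 5 and the four series in Section 6.

## 2. Preliminaries

### 2.1. Hermitian forms

Let $\Lambda=\mathbb Z[t^{\pm1}]$, with $\bar t=t^{-1}$, and put $\varpi=(1-t)(1-t^{-1})$. The specialization of a module $V$ or a form $\lambda$ at $t=\tau$ is written $V(\tau)$ or $\lambda(\tau)$. An element fixed by the involution is called *real*.

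Let $S$ be a commutative $\Lambda$-algebra with a compatible involution. Hermitian forms over $S$ are linear in the first argument. They are equipped with quadratic refinements $q$, which take values in $S/\{a-\bar a\}$ and satisfy
$$q(ax)=a\bar a\,q(x),\qquad q(x+y)=q(x)+q(y)+\lambda(x,y),\qquad \lambda(x,x)=q(x)+\overline{q(x)}.$$
A form admitting a refinement is *even*. Over $\mathbb Z$, $\Lambda$ and $\Lambda/(t^m-1)$ the refinement is unique, since in these rings each anti-invariant element has the form $a-\bar a$. A form over $\Lambda$ is even if and only if $\lambda(-1)$ is.

The hyperbolic module $H^N(S)$ has a basis $e_1,f_1,\dots,e_N,f_N$ with $\lambda(e_i,f_j)=\delta_{ij}$, such that $\lambda$ and $q$ vanish on $\langle e_i\rangle$ and on $\langle f_i\rangle$. Its automorphism group is $\mathbf U_N(S)$. A *Lagrangian complement* to a direct summand of half rank is a direct complement on which $\lambda$ and $q$ vanish.

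Let $Z\subset H^N(\Lambda)$ be a direct summand with a basis $z_1,\dots,z_N$. Choose $g_{ij}\in\Lambda$ with $g_{ij}+\bar g_{ji}=\lambda(z_i,z_j)$, and put
$$z_i^0=e_i+\sum_jg_{ij}f_j,\qquad z_i^1=e_i-\sum_j\bar g_{ji}f_j.$$
The $z_i^0$ have the same Gram matrix as the $z_i$. Their orthogonal complement $Z^1$ is spanned by the $z_i^1$, which have the opposite Gram matrix. Define
$$\mathcal X(S)=\{\gamma\in\mathbf U_N(S)\mid\gamma z_i=z_i^0\text{ for all }i\}.$$

**2.1.1. Lemma.**

1. *The map $\gamma\mapsto\gamma^{-1}\langle f_i\rangle$ identifies $\mathcal X(S)$ with the set of Lagrangian complements to $Z\otimes S$.*
2. *The set $\mathcal X(S)$ is nonempty if $S$ is a field, or a product of two fields interchanged by the involution.*
3. *If $S$ is complete with respect to an invariant ideal $J$, then $\mathcal X(S)\to\mathcal X(S/J)$ is onto.*

*Proof.* (1) A Lagrangian complement has a unique basis $l_j$ with $\lambda(z_i,l_j)=\delta_{ij}$, and $z_i\mapsto z_i^0$, $l_j\mapsto f_j$ is an isometry.

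(2) For a field this is Witt's extension theorem. For a product of two fields it says that two subspaces of the same dimension have a common complement.

(3) Lift the $l_j$ to vectors dual to the $z_i$. Choose $a_{ij}\in J$ with $a_{ij}+\bar a_{ji}=\lambda(l_i,l_j)$ and $a_{ii}=q(l_i)$. On the vectors $l_i-\sum_ja_{ij}z_j$, both $\lambda$ and $q$ vanish modulo $J^2$. Make them dual to the $z_i$ again, and iterate. ∎

**2.1.2. Lemma.** *If $S$ is local and $\gamma\in\mathbf U_N(S)$, then $\det\gamma=\pm u/\bar u$ for some unit $u\in S$.*

*Proof.* Over the residue field, every Lagrangian is transversal to a coordinate one. Hence, after composing $\gamma$ with some transpositions $e_i\leftrightarrow f_i$, we may assume that $\gamma\langle e_i\rangle$ is a graph over $\langle e_i\rangle$. After a further composition with a unipotent isometry, $\gamma$ preserves $\langle e_i\rangle$. It is then block triangular, with diagonal blocks $\alpha$ and $(\alpha^*)^{-1}$. ∎

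### 2.2. Links

Let $L\subset S^3$ be an oriented link, and let $G$ be the Seifert matrix of a connected Seifert surface. For an element $\tau\ne0,1$ of a field, $\eta_L(\tau)$ is the nullity of $G-\tau G^{\mathsf T}$. It equals the dimension of the first homology of $S^3\smallsetminus L$ with coefficients twisted by $\tau$. For a complex root of unity $\zeta\ne1$, $\sigma_L(\zeta)$ is the signature of $(1-\zeta)G+(1-\bar\zeta)G^{\mathsf T}$. We use the following standard facts.

- For a split union, $\sigma$ and $\eta+1$ are additive.
- An oriented band move changes $\sigma$ by at most 1.
- Let $L=T(p,r)$ be a torus link and $\zeta=e^{2\pi ix}$, $0<x<1$. Consider the numbers $a/p+b/r$ with $0<a<p$ and $0<b<r$. Those inside $(x,x+1)$ count the negative eigenvalues, and those outside $[x,x+1]$ count the positive ones.

### 2.3. Surgery

We need four results.

**2.3.1.** Let $D_1,D_2$ be closed oriented smooth 4-manifolds with fundamental group $\mathbb Z$. The modules $H_2(D_i;\Lambda)$ are free and unimodular, and every isometry between them is induced by a homeomorphism [11, Theorem 10.7A].

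**2.3.2.** A compact 5-dimensional topological $s$-cobordism with finite fundamental group, which is a product along the boundary, is a product [11, Theorem 7.1A].

**2.3.3.** An even unimodular form on a free $\Lambda$-module, with signature zero at $t=1$, becomes hyperbolic after adding some $H^r(\Lambda)$. This is the computation $L_4(\Lambda)=\mathbb Z$ of [22].

**2.3.4.** Let $A=\Lambda/(t^m-1)$, and let $\gamma\in\mathbf U_N(A)$ have determinant $\pm t^i$. Then, for some $r$, the isometry $\gamma\oplus\mathrm{id}$ lifts to $\mathbf U_{N+r}(\Lambda)$.

Indeed, $SK_1(A)=0$ by [19], so $\gamma$ is simple. Since $L_5^s(\mathbb Z_m)=0$, see [2], [14], it stably belongs to Wall's group $RU$, see [26, Chapter 6]. That group is generated by the transpositions $e_i\leftrightarrow f_i$, the unipotent isometries given by matrices $a-a^*$, and the hyperbolic extensions of elementary matrices and of units $\pm t^i$. Each of these lifts to $\Lambda$.

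## 3. The topological aspects

### 3.1. Surfaces with infinite cyclic group

A *$\mathbb Z$-surface* is a compact connected oriented smooth surface $F$ whose complement has fundamental group $\mathbb Z$. It is either properly embedded in $B^4$ with nonempty boundary $L$, or closed in $S^4$.

Let $W$ be the exterior of $F$. We trivialize the normal bundle so that the map $W\to S^1$ restricts to the projection on $F\times S^1$. Let $V=H_2(W;\Lambda)$, with intersection form $\lambda$. Let $Y$ be the double covering ramified at $F$, and put $n=b_1(F)$.

**3.1.1. Lemma.**

1. *The space $W$ is homotopy equivalent to a wedge of a circle and $n$ two-spheres. The map $a\mapsto a\times S^1$ identifies $H_1(F)$ with $H_2(W)=V(1)$.*
2. *One has $\lambda=(1-t)\omega$, where $\omega(1)$ is, up to sign, the intersection form of $F$. Also $\lambda(x,x)=\varpi\,c(x)$ with $c(x)$ real. For each component $K$ of $L$ there is $x\in V$ with $c(x)(1)=\pm\operatorname{lk}(K,L\smallsetminus K)$.*
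3. *The manifold $Y$ is simply connected, and $H_2(Y)=V(-1)$ with the even form $\frac12\lambda(-1)=\omega(-1)$.*
4. *For $F\subset B^4$, the rank of $\lambda(\tau)$ is $n-\eta_L(\tau)$, and the signature of $\lambda(\zeta)$ is $\sigma_L(\zeta)$.*

*Proof.* (1) The boundary $\partial W$ is connected, and its fundamental group maps onto $\mathbb Z$. Hence $V$ is free and $H_i(W;\Lambda)=0$ for $i\ge3$, see [6, §3]. Now use Whitehead's theorem and Alexander duality.

(2) By (1), $\lambda(1)=0$, which gives both divisibilities. For an oriented curve $a\subset F$, a lift of $a\times\mathrm{pt}$ bounds a chain $d_a$ in the universal covering of $W$. The chain $(1-t)d_a$ and an annulus in the boundary form a cycle $x_a$ lying over $a\times S^1$. Hence $\omega(x_a,x_b)(1)=\pm\,d_a\cdot(b\times S^1)=\pm\,a\cdot b$.

For $a=K$, take a disjoint parallel copy $K'\subset F$. The two annuli are disjoint, so $c(x_K)(1)=d_K\cdot d_{K'}$. Up to sign this is the framing of $K$, which is $-\operatorname{lk}(K,L\smallsetminus K)$.

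(3) The second homology of the double covering of $W$ is $V/(t^2-1)$. Attaching $F\times D^2$ kills the fundamental group and the lifts of the tori $a\times S^1$, which span $(1+t)V$. Intersection numbers in the double covering are given by $\frac12(\lambda(1)+\lambda(-1))$. In particular $x^2=2c(x)(-1)$.

(4) With coefficients twisted by $\tau\ne1$, the spaces $F\times S^1$ and $L\times S^1$ are acyclic, and $H_1(W)=0$. So the cokernel of $\lambda(\tau)$ is the twisted group $H_1(\partial W)=H_1(S^3\smallsetminus L)$. The statement on signatures is Viro's theorem [25]. ∎

For $F\subset B^4$, define the *transcendental lattice* $\mathcal T_F=H_2(Y)/\ker$. The boundary $M=\partial Y$ depends only on $L$, and the boundary homomorphism identifies $\operatorname{discr}\mathcal T_F=\mathcal T_F^*/\mathcal T_F$ with $\operatorname{Tors}H_1(M)$.

**3.1.2. Definition.** Two $\mathbb Z$-surfaces $F,F'\subset B^4$ with the same boundary have *matching lattices* if there is an isometry $\mathcal T_F\to\mathcal T_{F'}$ inducing the identity of $\operatorname{Tors}H_1(M)$.

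### 3.2. The union of two exteriors

Let $F,F'\subset B^4$ be $\mathbb Z$-surfaces with the same oriented boundary and the same genus. Objects attached to $F'$ carry a prime. The closed surface $\hat F=F\cup-F'\subset S^4$ is a $\mathbb Z$-surface, and objects attached to it carry a hat.

The lattice $H_2(\hat Y)$ is even, unimodular and of signature zero, hence hyperbolic. By Lemma 3.1.1, its reduction modulo 2 is $H_1(\hat F;\mathbb F_2)$ with the intersection form.

**3.2.1. Lemma.** *The identification $\operatorname{discr}\mathcal T_F=\operatorname{discr}\mathcal T_{F'}$ respects the quadratic discriminant forms. If the lattices match, then $H_2(Y)$ has a Lagrangian complement in $H_2(\hat Y)$.*

*Proof.* The sublattices $H_2(Y)$ and $H_2(-Y')$ are primitive, and each is the orthogonal complement of the other. Their intersection is their common kernel $R=H_2(M)$. Thus $R^\perp/R$ is an even unimodular extension of $\mathcal T_F\oplus-\mathcal T_{F'}$. By the Mayer–Vietoris sequence, its gluing map is, up to sign, the identification through $\operatorname{Tors}H_1(M)$. This proves the first claim.

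If $g$ is an isometry as in Definition 3.1.2, then the graph of $\pm g$ on $\mathcal T_F^*$ lies in $R^\perp/R$. It is a Lagrangian complement to $\mathcal T_F$ there. Since $H_2(\hat Y)$ is even, it splits orthogonally as $(R^\perp/R)\oplus(R\oplus R^*)$ with $R^*$ isotropic. Add $R^*$ to the graph. ∎

A diffeomorphism $\varphi\colon F\to F'$ identical on $L$ gives an identification $\partial W=\partial W'$ compatible with the maps to $S^1$. The closed manifold $D=W\cup-W'$ has fundamental group $\mathbb Z$. Put $U=H_2(D;\Lambda)$.

The module $H_3(D,W;\Lambda)=H^1(W';\Lambda)$ is torsion, and $H_2(D,W;\Lambda)=H^2(W';\Lambda)$ is free of rank $n$. Hence $V$ is a direct summand of $U$ of half rank. As $\lambda(1)=0$ on $V(1)$, the signature of $U(1)$ is zero.

**3.2.2. Proposition.** *One can choose $\varphi$ so that $U$ is even. If the lattices match, one can arrange in addition that $V(-1)$ has a Lagrangian complement in $U(-1)$.*

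*Proof.* The map $\varphi$ identifies $\hat F$ with $\partial(F\times I)$, and $D=\hat W\cup(F\times I\times S^1)$. Let $P_\varphi$ be the kernel of $H_1(\hat F;\mathbb F_2)\to H_1(F\times I;\mathbb F_2)$. It is a complement to $H_1(F;\mathbb F_2)$, isotropic for the intersection form.

*Every isotropic complement is of the form $P_\varphi$.* Two such complements are related by a symplectic automorphism fixing $H_1(F;\mathbb F_2)$ pointwise. Put $E'=H_1(F';\mathbb F_2)=H_1(F;\mathbb F_2)^\perp$, and let $E_0$ be the kernel of the form on $E'$. The pointwise stabilizer has a filtration with three quotients: $Sp(E'/E_0)$, $\operatorname{Hom}(E'/E_0,E_0)$, and the symmetric tensors in $E_0\otimes E_0$. These are generated, respectively, by the transvections $T_v$, the products $T_vT_{v+r}$, and the transvections $T_r$, where $v\in E'$ and $r\in E_0$. Each nonzero class in $E'$ is represented by a simple closed curve in $F'$. So all these transvections are realized by composing $\varphi$ with Dehn twists.

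*Computation of $U(-1)$.* This unimodular lattice contains, with finite index, the group $\hat V(-1)=H_2(\hat Y)$ with its form doubled. Suppose that $x\in H_2(\hat Y)$ reduces to an element $a\in P_\varphi$. Its image in $U(-1)/2=H_2(D;\mathbb F_2)$ is the class of $a\times S^1$, which is zero. Therefore
$$U(-1)\supset\{x/2\mid x\in H_2(\hat Y),\ x\bmod2\in P_\varphi\}.$$
The right-hand side has determinant $\pm2^{2n}/(2^n)^2=\pm1$, so the inclusion is an equality. The square of $x/2$ is $\frac12x^2$, where $x^2$ is computed in $\hat Y$. Thus $U$ is even if and only if the quadratic form $\frac12x^2\bmod2$ vanishes on $P_\varphi$.

This quadratic form is hyperbolic, so a complement on which it vanishes exists by Witt's theorem. If the lattices match, let $\mathcal L$ be given by Lemma 3.2.1 and take $P_\varphi=\mathcal L\bmod2$. Then $U(-1)=V(-1)\oplus\frac12\mathcal L$, as required. ∎

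### 3.3. The cobordism

Let $C$ be a reduced curve in a compact complex surface $\Sigma$. Let $B\subset\Sigma$ be a smooth ball with $(B,B\cap C)=(B^4,F)$, and put $C'=(C\smallsetminus F)\cup F'$.

For $r\ge0$ and $N=n+r$, let $z_1,\dots,z_N\in U\oplus H^r(\Lambda)$ be a basis of $V$ followed by $e_1,\dots,e_r$.

**3.3.1. Proposition.** *Assume that $\pi=\pi_1(\Sigma\smallsetminus C)$ is finite and that the order of a meridian of $F$ in $\pi$ divides $m$. Assume also that there is an isometry $\psi\colon U\oplus H^r(\Lambda)\to H^N(\Lambda)$ with*
$$\lambda(\psi z_i,f_j)\equiv\delta_{ij}\pmod{t^m-1}.$$
*Then $C$ and $C'$ are homeomorphic.*

*Proof.* Let $Q_0$ be the boundary connected sum of $S^1\times B^4$ and $N$ copies of $S^2\times B^3$. Identify $H_2(\partial Q_0;\Lambda)$ with $H^N(\Lambda)$ so that the $f_j$ bound in $Q_0$. By 2.3.1, $\psi$ is induced by a homeomorphism $D\mathbin\#r(S^2\times S^2)\to\partial Q_0$. We form the connected sum inside $W'$.

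Attach 3-handles to $Q_0$ along the standard spheres $e_1,\dots,e_r$ of the summands. The result is a 5-manifold $Q$ with $\partial Q=D$, and the inclusions of $W$ and $W'$ into $Q$ induce isomorphisms of fundamental groups.

Both $W$ and $Q_0$ are homotopy equivalent to wedges of a circle and two-spheres. Hence $C_*(Q,W;\Lambda)$ is equivalent to the complex $\Lambda^N\to\Lambda^N$, in degrees 3 and 2, with matrix $\lambda(\psi z_i,f_j)$. The equivalence is simple, since $Wh(\mathbb Z)=0$.

Let $\Omega\supset W$ and $\Omega'\supset W'$ be the exteriors of $C$ and $C'$. Gluing $Q$ to $\Omega\times I$ along $W\times1$ gives a cobordism from $\Omega$ to $\Omega'$ which is a product along the boundary. By van Kampen's theorem, both inclusions induce isomorphisms of fundamental groups. The chain complex of the cobordism relative to $\Omega$ is $\mathbb Z[\pi]\otimes_\Lambda C_*(Q,W;\Lambda)$, and over $\mathbb Z[\pi]$ the matrix above is the identity. So this is an $s$-cobordism.

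By 2.3.2, the identification $\partial\Omega=\partial\Omega'$ extends to a homeomorphism $\Omega\to\Omega'$. Extend it over the neighborhoods of the curves by $\varphi\times\mathrm{id}_{D^2}$ inside $B$ and by the identity outside $B$. ∎

## 4. The main theorem

### 4.1. The statement

**4.1.1. Definition.** A $\mathbb Z$-surface $F\subset B^4$ with boundary $L$ and $n=b_1(F)$ is *$m$-flexible* if the following hold.

1. Either $F$ has positive genus, or $\operatorname{lk}(K,L\smallsetminus K)$ is prime to $m$ for some component $K$ of $L$.
2. One has $\eta_L(\tau)<n$ for each $m$-th root of unity $\tau\ne1$ in a finite field.
3. For each divisor $d\ge3$ of $m$, there is a primitive $d$-th root of unity $\zeta\in\mathbb C$ with $|\sigma_L(\zeta)|+\eta_L(\zeta)<n$.

These conditions involve only $L$ and the genus of $F$. The last inequality says that $\lambda(\zeta)$ is indefinite.

**4.1.2. Theorem.** *Let $F,F'\subset B^4$ be $m$-flexible $\mathbb Z$-surfaces with the same oriented boundary and the same genus. If $m$ is even, assume that their lattices match.*

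*Let $C$ be a reduced curve in a compact complex surface that meets a smooth ball in $F$. Assume that the group of $C$ is finite and that the order of a meridian of $F$ in it divides $m$. Then $C$ is homeomorphic to $(C\smallsetminus F)\cup F'$.*

### 4.2. The arithmetic

We use the notation of Subsection 2.1 and put $A=\Lambda/(t^m-1)$.

**4.2.1. Proposition.** *Let $Z\subset H^N(\Lambda)$ be a free direct summand of rank $N$ on which $\lambda(1)=0$. Write $\lambda(z,z)=\varpi\,c(z)$ for $z\in Z$. Assume that:*

1. *no maximal ideal of $\Lambda$ contains $1+t+\dots+t^{m-1}$ and all the $c(z)$;*
2. *for each divisor $d\ge3$ of $m$, the space $Z(\zeta)$ is indefinite for some primitive $d$-th root of unity $\zeta$;*
3. *if $m$ is even, $Z(-1)$ has a Lagrangian complement.*

*Then $\mathcal X(A)$ has an element of determinant $\pm t^{2j}$ for some $j\in\mathbb Z$.*

*Proof.* Conditions (1) and (2) hold for $Z^1$ as well, since it carries the opposite form.

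*Step 1: the points $t=\pm1$.* Let $A_0=A/(t^2-1)$. The summand $Z(1)$ is itself a Lagrangian. Its Lagrangian complements, over $\mathbb Z$ or over $\mathbb F_2$, form a nonempty affine space over the alternating matrices. In particular, each complement over $\mathbb F_2$ lifts to $\mathbb Z$.

If $m$ is odd, then $A_0=\mathbb Z$ with $t=1$. If $m$ is even, then $A_0$ is the fiber product over $\mathbb F_2$ of two copies of $\mathbb Z$, with $t=1$ and $t=-1$. In this case take the complement at $t=-1$ given by (3), and lift its reduction modulo 2 to $t=1$. In both cases we obtain $\gamma_0\in\mathcal X(A_0)$. Put $\epsilon=\det\gamma_0(1)=\pm1$.

*Step 2: local solutions.* The ring $\hat A=A\otimes\hat{\mathbb Z}$ is the product of the completions of $A$ at its maximal ideals $\mathfrak m$. Group these into factors $S$ according to the orbits of the involution. Call $S$ *special* if $t\equiv\pm1\bmod\mathfrak m$; such a factor is local.

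By Lemma 2.1.1, each factor has an element $\gamma_S\in\mathcal X(S)$, and for special $S$ we can take $\gamma_S\equiv\gamma_0\bmod(t^2-1)$.

For special $S$, Lemma 2.1.2 gives $\det\gamma_S=\pm u_S/\bar u_S$. The sign equals $\det\gamma_0(1)$ if $t\equiv1$, and it equals $\det\gamma_0(-1)$ if $m$ is even and $t\equiv-1$. For even $m$, the ideal $\mathfrak m=(2,t-1)$ shows that these two numbers agree. Thus $\det\gamma_S=\epsilon\,u_S/\bar u_S$ for all special $S$.

For $\mathfrak m=(p,t-1)$ one has $S/\varpi=\hat{\mathbb Z}_p\oplus(\hat{\mathbb Z}_p/m)(t-1)$, where $\hat{\mathbb Z}_p$ is the ring of $p$-adic integers. In this quotient $t^j=1+j(t-1)$. By the Chinese remainder theorem, there is a single $j\in\mathbb Z$ such that
$$t^{-j}u_S\in\hat{\mathbb Z}_p+\varpi S\quad\text{for all these factors }S.\tag{4.2.2}$$

*Step 3: correcting the determinants.* We compose each $\gamma_S$ with an isometry of $\lambda$ that fixes the $z_i^0$ and is the identity modulo $t^2-1$, so as to make the determinant equal to $\epsilon t^{2j}$. From here on we need not keep track of $q$, because over $A$ it is determined by $\lambda$.

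Suppose that $S$ is not special. Then $t^2-1$ is a unit, and by (1) there is $v\in Z^1$ with $\lambda(v,v)$ a unit of $S$. For any $\delta\in S$ with $\delta\bar\delta=1$, the map multiplying $v$ by $\delta$ and fixing $v^\perp$ is an isometry of determinant $\delta$. This gives the correction.

If $\mathfrak m=(p,t-1)$ and $p\nmid m$, then $t=1$ in $S$, and no correction is needed.

For each remaining special factor, (1) gives $v\in Z^1$ with $\lambda(v,v)=\varpi c$, where $c$ is a real unit of $S$. Every element of $S$ can be written as $\alpha+\beta(1+t)$ with $\alpha,\beta$ real. We claim that
$$t^{-j}u_S=\alpha w,\qquad w=1+\varpi(1+t)y,$$
with $\alpha$ a real unit and $y$ real. If $t\not\equiv1$, this holds because $1+t\in\mathfrak m$ and $\varpi$ is a unit. If $t\equiv1$, then (4.2.2) allows us to take $\alpha$ a unit and $\beta$ a real multiple of $\varpi$. Hence $\det\gamma_S=\epsilon t^{2j}w/\bar w$.

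Put $b=-(t-t^{-1})y/c$, so that $\bar b=-b$. Since $\varpi(1+t)=(1-t)(t-t^{-1})$, we have $w=1-b(1-t)c$, and therefore $\bar w-w=b\,\lambda(v,v)$. Consider
$$\kappa(x)=x+a\,\lambda(x,v)\,v,\qquad a=b/w.$$
One has
$$a+\bar a+a\bar a\,\lambda(v,v)=\frac{b(\bar w-w)-b^2\lambda(v,v)}{w\bar w}=0,$$
so $\kappa$ preserves $\lambda$. It fixes the $z_i^0$, it is the identity modulo $t^2-1$, and $\det\kappa=1+a\lambda(v,v)=\bar w/w$. Thus $\kappa\gamma_S$ has determinant $\epsilon t^{2j}$.

Together, the corrected elements form an isometry $\hat\gamma$ over $\hat A$. It takes $z_i$ to $z_i^0$, reduces to $\gamma_0$, and has determinant $\epsilon t^{2j}$.

*Step 4: approximation.* One has $A\otimes\mathbb Q=(A_0\otimes\mathbb Q)\times\prod K_d$, where $K_d=\mathbb Q(\zeta_d)$ and $d\ge3$ runs over the divisors of $m$.

Fix $d$, and let $K_d^+$ be the real subfield of $K_d$. Consider the variety $\mathcal Y_d$ over $K_d^+$ of isometries that take $z_i$ to $z_i^0$ and have determinant $\epsilon t^{2j}$. It has a rational point: use Witt's theorem, and correct the determinant along an anisotropic vector of $Z^1\otimes K_d$.

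Hence $\mathcal Y_d$ is isomorphic to the subgroup of the special unitary group fixing all $z_i^0$. This subgroup is the semidirect product of a unipotent group and the special unitary group of $(Z^1\otimes K_d)/\ker$. By (2), the latter is simply connected, almost simple, and noncompact at some real place. By the strong approximation theorem [20, Proposition 7.1 and Theorem 7.12], the rational points of $\mathcal Y_d$ are dense in its points over the finite adeles.

Choose a rational point $\gamma_d$ close to the $d$-th component of $\hat\gamma$, and let $\gamma=(\gamma_0,(\gamma_d))$. Since $\hat A$ is open in $\hat A\otimes\mathbb Q$, the entries of $\gamma$ lie in $\hat A\cap(A\otimes\mathbb Q)=A$. Thus $\gamma\in\mathcal X(A)$ and $\det\gamma=\epsilon t^{2j}$. ∎

### 4.3. Proof of Theorem 4.1.2

Choose $\varphi$ by Proposition 3.2.2. By 2.3.3, we can identify $U\oplus H^r(\Lambda)$ with $H^N(\Lambda)$ for some $r$. Let $Z=V\oplus\langle e_1,\dots,e_r\rangle$, as in Subsection 3.3. Conditions (2) and (3) of Proposition 4.2.1 hold by flexibility and by the choice of $\varphi$.

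To check condition (1), suppose that a maximal ideal $\mathfrak m$ contains $1+\dots+t^{m-1}$ and all $c(x)$, $x\in V$. Let $p$ be its residue characteristic and $\tau=t\bmod\mathfrak m$.

*The case $\tau\ne1$.* Taking the squares of $x+y$ and $tx+y$, we get
$$\lambda(x,y)+\lambda(y,x)\equiv0,\qquad\tau\lambda(x,y)+\tau^{-1}\lambda(y,x)\equiv0.$$
If $\tau^2\ne1$, this gives $\lambda(\tau)=0$. If $\tau=-1$, then $p$ is odd and $\lambda(\tau)$ is symmetric, so again $\lambda(\tau)=0$. This contradicts 4.1.1(2).

*The case $\tau=1$.* Here $p\mid m$. By Lemma 3.1.1(2), all numbers $\operatorname{lk}(K,L\smallsetminus K)$ are divisible by $p$. Moreover,
$$c\bigl(x+(1-t)y\bigr)(1)-c(x)(1)=2\omega(x,y)(1),$$
$$\bigl(c(x+y)-c(x)-c(y)\bigr)(-1)=\omega(x,y)(-1).$$
The first identity for odd $p$, and the second for $p=2$, show that the intersection form of $F$ vanishes modulo $p$. So $F$ has genus zero, contradicting 4.1.1(1).

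Proposition 4.2.1 now gives $\gamma\in\mathcal X(A)$ of determinant $\pm t^{2j}$. After increasing $r$, it lifts to an isometry $\psi$ over $\Lambda$ by 2.3.4. Since $\lambda(z_i^0,f_j)=\delta_{ij}$, Proposition 3.3.1 applies. ∎

## 5. Plane curves

### 5.1. The ball

Let $C\subset\mathbb P^2$ be an irreducible curve of degree $m$ with abelian group, so that the group is $\mathbb Z_m$. For now its singularities are arbitrary. For a singular point $P$, let $\mu_P$ be its Milnor number, and let $\eta_P,\sigma_P$ be the invariants of its link.

Remove from $\mathbb P^2$ a tubular neighborhood of a generic line and Milnor balls about the singular points. Remove also neighborhoods of disjoint arcs, missing $C$, that join the Milnor balls to the neighborhood of the line. What remains is a ball $B$.

The surface $F=B\cap C$ is a $\mathbb Z$-surface. Indeed, the fundamental group of the complement of $C$ and a generic line is a central extension of $\mathbb Z_m$, hence abelian. The boundary $L$ of $F$ is the split union of $T(m,m)$ and the mirror images of the links of the singular points.

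Let $C'$ be another such curve, of the same degree and with the same topological types of singularities. Identify the removed parts, and extend the identification over the ball. Then $C'$ becomes $(C\smallsetminus F)\cup F'$, where $F'$ is a $\mathbb Z$-surface of the same genus as $F$.

Condition 4.1.1(1) holds, since a component of $T(m,m)$ has linking number $m-1$ with the rest of $L$.

Let $\tau^m=1$ and $\tau\ne1$. The complement of $T(m,m)$ is the product of a circle, on which the coefficients are untwisted, and a sphere with $m$ holes. So $\eta_{T(m,m)}(\tau)=m-2$. Since $b_1(F)=(m-1)^2-\sum_P(\mu_P-1)$, Lemma 3.1.1(4) gives
$$\operatorname{rank}\lambda(\tau)=m^2-3m+3-\sum_P\bigl(\mu_P+\eta_P(\tau)\bigr).\tag{5.1.1}$$

Let $\zeta=e^{2\pi ix}$ with $x=j/m$. The positive index of $T(m,m)$ at $\zeta$ is $\binom{j-1}2+\binom{m-j-1}2$. Hence the inertia indices of $\lambda(\zeta)$ are
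$$
\begin{aligned}
b^+(x)&=m^2\bigl(\tfrac12-x+x^2\bigr)-\tfrac32m+2-\sum\nolimits_PN_P^+(x),\\
b^-(x)&=m^2\bigl(\tfrac12+x-x^2\bigr)-\tfrac32m+1-\sum\nolimits_PN_P^-(x),
\end{aligned}\tag{5.1.2}
$$
where $N_P^\pm(x)=\frac12(\mu_P+\eta_P(\zeta)\pm\sigma_P(\zeta))$. Theorem 4.1.2 therefore gives the following.

**5.1.3. Corollary.** *Let $C,C'$ be as above. Assume that all numbers (5.1.1) are positive. Assume that each divisor $d\ge3$ of $m$ is the denominator of a reduced fraction $x\in(0,1)$ with $b^+(x)>0$ and $b^-(x)>0$. If $m$ is odd, or if the lattices of $F$ and $F'$ match, then $C$ and $C'$ are homeomorphic.* ∎

### 5.2. The counts

Now let all singular points be simple. Put $w_P=\mu_P+1-1/|G_P|$, where $G_P\subset SL_2(\mathbb C)$ is the finite group of the same type as $P$.

Miyaoka's inequality [17] states that $\sum w_P\le c_2-\frac13K^2$ for disjoint $\mathbf{ADE}$ configurations on a surface with nef canonical class. For even $m\ge6$, the resolved double plane has $c_2=m^2-3m+6$ and $K^2=\frac12(m-6)^2$. For odd $m$, first add a generic line to $C$, which creates $m$ nodes. In both cases we obtain
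$$\sum\nolimits_Pw_P\le\tfrac56\,m(m-1).\tag{5.2.1}$$

**5.2.2. Lemma.** *For a simple singular point and $\tau\ne1$, one has $\mu_P+\eta_P(\tau)\le\frac98w_P$. For $\frac1{12}\le x\le\frac13$, one has*
$$N_P^+(x)\le\bigl(\tfrac12-\tfrac34x\bigr)w_P,\qquad N_P^-(x)\le\theta\,(1+x)\,w_P,$$
*where $\theta=\frac8{13}$ if $x<\frac16$ and $\theta=\frac9{14}$ if $x\ge\frac16$.*

*Proof.* The Seifert matrix $G$ is triangular, with $-1$ on the diagonal and an entry 1 for each edge of the Dynkin graph.

A vector in the kernel of $G-\tau G^{\mathsf T}$ that vanishes at the end of the longest leg vanishes along that leg and at the trivalent vertex, if there is one. It then vanishes on a leg of length one, since $\tau\ne1$, and therefore on the third leg. So $\eta_P(\tau)\le1$. For a node, $\eta_P(\tau)=0$. For $\mu_P\ge2$, one has $w_P\ge\frac89(\mu_P+1)$. This proves the first claim.

Let $\hbar$ be the Coxeter number, and let $e$ run over the exponents. The adjacency matrix of the Dynkin graph has eigenvalues $2\cos(\pi e/\hbar)$. Since the graph is a tree, the eigenvalues of $(1-\zeta)G+(1-\bar\zeta)G^{\mathsf T}$ are positive multiples of $\cos(\pi e/\hbar)-\sin\pi x$. Using the symmetry $e\mapsto\hbar-e$, we get
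$$N_P^+=\#\{e\mid e/\hbar\ge\tfrac12+x\},\qquad N_P^-=\#\{e\mid e/\hbar\le\tfrac12+x\}.$$

For $\mathbf A_{\hbar-1}$ with $\hbar\ge6$, one has $N_P^\pm\le(\frac12\mp x)\hbar$ and $\hbar\le\frac{36}{35}w_P$. These imply both inequalities.

For $\mathbf D_n$, one has $w_P\ge n+\frac78$ and
$$N_P^+\le(\tfrac12-x)(n-1)+\tfrac12,\qquad N_P^-\le(\tfrac12+x)(n-1)+\tfrac32.$$
It suffices to compare the two sides at $n=4$ and their slopes in $n$.

Seven types remain. For these, $N_P^\pm$ are monotone step functions, and the inequalities are checked directly at $x=\frac1{12}$, $x=\frac13$ and the jumps $x=e/\hbar-\frac12$. The data are as follows.

| Type | $w_P$ | $\hbar$ | Exponents |
|---|---|---|---|
| $\mathbf A_n$, $n\le4$ | $n+1-\frac1{n+1}$ | $n+1$ | $1,\dots,n$ |
| $\mathbf E_6$ | $7-\frac1{24}$ | 12 | 1, 4, 5, 7, 8, 11 |
| $\mathbf E_7$ | $8-\frac1{48}$ | 18 | 1, 5, 7, 9, 11, 13, 17 |
| $\mathbf E_8$ | $9-\frac1{120}$ | 30 | 1, 7, 11, 13, 17, 19, 23, 29 |

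∎

**5.2.3. Proposition.** *If $m\ge126$, then $F$ is $m$-flexible, and all numbers (5.1.1) are at least 2.*

*Proof.* By (5.2.1) and Lemma 5.2.2, the numbers (5.1.1) are at least $\frac1{16}(m^2-33m+48)\ge2$.

Let $x\in[\frac1{12},\frac13]$. The same two statements give
$$b^+(x)\ge m^2\bigl(\tfrac1{12}-\tfrac38x+x^2\bigr)-\tfrac32m\ge\tfrac1{21}m^2-\tfrac32m>0.$$
The function $\frac12+x-x^2-\frac56\theta(1+x)$ is concave on each of the two intervals where $\theta$ is constant. Its smallest endpoint value is $\frac1{126}$, attained at $x=\frac13$. Since $\frac56\theta(1+x)>\frac12$, we get
$$b^-(x)>\tfrac1{126}m^2-m\ge0.$$

It remains to find, for each $d\ge3$, a reduced fraction $j/d$ in $[\frac1{12},\frac13]$. For $d\le12$, take $j=1$. For odd $d>12$, take $j$ with $4j-d=\pm1$. For even $d>12$, take an odd $j$ with $4j-d\in\{-8,-2,2,4\}$. ∎

### 5.3. Proof of Theorem 1.1.1 and Corollary 1.1.2

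For odd $m$, the theorem follows from Proposition 5.2.3 and Theorem 4.1.2. Let $m$ be even.

The manifold $Y$ is obtained from $X$ by removing neighborhoods of the exceptional curves, of the pull-back of the line, and of some arcs. Hence $\mathcal T_F=\mathcal T_C$, and
$$\operatorname{discr}\mathcal T_C=\operatorname{Tors}H_1(M)=\mathbb Z_2\oplus\bigoplus\nolimits_PH_1(S^3/G_P).$$
The right-hand side is the discriminant of the sublattice spanned by $h$ and the exceptional classes. This sublattice is thus primitive, and the displayed identification is the gluing map that recovers $H_2(X)$, cf. [9, §3.3].

*Curves that are not maximizing.* By Lemma 3.2.1, the indefinite even lattices $\mathcal T_C$ and $\mathcal T_{C'}$ have the same discriminant form. They also have the same signature. Let $\ell_p$ be the minimal number of generators of the $p$-part of the discriminant.

By Nikulin's theorem [18, Theorem 1.14.2], these lattices are isometric and every automorphism of the discriminant form lifts to an isometry, provided that:

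- $\operatorname{rank}\mathcal T_C\ge\ell_p+2$ for all odd $p$;
- if $\operatorname{rank}\mathcal T_C=\ell_2$, the discriminant form has an orthogonal summand $\mathbb Z_2\oplus\mathbb Z_2$ with integral squares.

Under these two conditions the lattices match, and Corollary 5.1.3 proves (1).

For odd $p$, the difference $\operatorname{rank}\mathcal T_C-\ell_p$ is the number (5.1.1) for $\tau=-1\in\mathbb F_p$. It is at least 2.

For $p=2$, the difference is twice the genus of $C$, by Lemma 3.1.1. So we may assume that $C$ is rational, that is, $\sum\delta_P=\frac12(m-1)(m-2)$. For all types other than $\mathbf A_1$ and $\mathbf D_4$, one has $w_P\ge1.7\,\delta_P$. If $C$ had no point $\mathbf D_4$ and at most two nodes, we would get
$$\sum\nolimits_Pw_P\ge0.85\,(m-1)(m-2)-0.4,$$
which contradicts (5.2.1) for $m\ge126$. The discriminants of $\mathbf D_4$ and $3\mathbf A_1$ both have a summand of the required kind. This proves (1).

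*Maximizing curves: sufficiency.* An isomorphism of homological types gives an isometry $\mathcal T_C\to\mathcal T_{C'}$. On each group $H_1(S^3/G_P)$ it acts as an isomorphism of Dynkin graphs does.

Every such action comes from an analytic isomorphism of the germs of the curves, lifted to the double planes. Indeed, the symmetries of $\mathbf D_{2n}$ are induced by permutations of the branches. For the other types they act by $\pm1$, and $-1$ is induced by the deck transformation.

Use these isomorphisms of germs in Subsection 5.1. The lift at $P$ can be prescribed, because adding a meridian of $C$ to the arc leading to $P$ exchanges the two lifts. With these choices the lattices match, and Corollary 5.1.3 applies.

*Maximizing curves: necessity.* Complex conjugation does not change the isomorphism class of a homological type. So we may assume that the given homeomorphism preserves the orientations of the curves.

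It lifts to the singular double planes. Removing their singular points, we get an isometry of the orthogonal complements of the exceptional classes, and it preserves $h$. On the discriminants it is given by the local isomorphisms of the groups $H_1(S^3/G_P)$. It extends to an isomorphism of homological types once each of these is induced by an isomorphism of Dynkin graphs.

For $\mathbf E_n$ and $\mathbf D_{2n+1}$, the group has no automorphisms other than $\pm1$. For $\mathbf D_{2n}$, the map is determined by the bijection of the branches. For $\mathbf A_{n-1}$, the local homeomorphism gives an $h$-cobordism of lens spaces, acting on $\mathbb Z_n$ by a unit $u$. The invariance of the $\rho$-invariant [26, Chapter 14] gives $\cot^2(\pi u/n)=\cot^2(\pi/n)$, so $u=\pm1$. This proves (2).

Finally, nodes and cusps satisfy $\mu_P\le\frac34w_P$. By (5.2.1), a curve with only these singularities has $\mu(C)\le\frac58m(m-1)$ and is not maximizing. This gives Corollary 1.1.2. ∎

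## 6. Example: pseudo-trees

### 6.1. The braid

We recall the description in [9, §5]. A surface in one of the four series is encoded by a planar tree with $k+1$ leaves $v_1,\dots,v_{k+1}$, numbered cyclically, and $k-1$ trivalent nodes. Here $k=2s$ or $2s-1$, according to the series.

Let $l_i$ be the number of vertices on the path from $v_i$ to $v_{i+1}$, and put $n_i=l_i+\dots+l_k$. The trigonal curve $C$ has one singular fiber for each leaf and one further singular fiber. The braid monodromies at the leaves are
$$\beta_i=\sigma_1^{n_i}\sigma_2\sigma_1^{-n_i}\quad(1\le i\le k),\qquad\beta_{k+1}=\sigma_2\ \text{ or }\ \sigma_2\Delta^2.$$
Here $\sigma_1,\sigma_2$ are the Artin generators, $\Delta^2=(\sigma_1\sigma_2)^3$, and the choice of $\beta_{k+1}$ depends only on the series. For $s>1$, the group of $C\cup E$ is finite cyclic [9, §5.7].

Take a disk in the base containing exactly the first $k$ singular fibers. Let $B\subset\Sigma\smallsetminus E$ be its product with a large disk in the fiber. Then $F=B\cap C$ is a smooth surface of Euler characteristic $3-k$. Its boundary is the closure of the braid
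$$\beta=\beta_k\cdots\beta_1=\sigma_1^{l_k}\sigma_2\,\sigma_1^{l_{k-1}}\sigma_2\cdots\sigma_1^{l_1}\sigma_2\,\sigma_1^{-n_1}.$$

**6.1.1. Lemma.** *One has $\beta=\Delta^{2k-2}\sigma_1^2\sigma_2\sigma_1^{3-5k}$.*

*Proof.* For $k\ge2$, there are two leaves $v_i,v_{i+1}$ with $i<k$ adjacent to one node. Then $l_i=3$, and removing these two leaves decreases the neighboring numbers $l_{i\pm1}$ by one. The identity $\sigma_2\sigma_1^3\sigma_2=\Delta^2\sigma_1^{-1}\sigma_2\sigma_1^{-1}$ performs the same operation on the word above.

For $k=1$ one has $l_1=2$. By induction, $\beta=\Delta^{2k-2}\sigma_1^2\sigma_2\sigma_1^a$ for some $a$, and the exponent sum gives $a=3-5k$. ∎

Over the complementary disk there are two singular fibers. By the lemma, their braid monodromies do not depend on the tree. Since the braid monodromy determines the topology of a curve [4], the parts of the pairs $(\Sigma,C\cup E)$ outside $B$ are identified with each other. On $\partial B$ this is the tautological identification of the closed braids $\beta$. Thus any two of our pairs differ by a replacement of $F$.

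### 6.2. The lattice

The manifold $Y$ is a Lefschetz fibration over a disk, and its fiber is a punctured torus. Let $a$ and $b$ be the suitably oriented cycles corresponding to $\sigma_1$ and $\sigma_2$. The vanishing cycles are $b+n_ia$.

The differences $y_1,\dots,y_{k-1}$ of consecutive thimbles have boundaries $l_ia$. They span a lattice $\mathcal P$ with
$$y_i^2=l_i-2,\qquad y_i\cdot y_{i+1}=1,\qquad y_i\cdot y_j=0\quad(|i-j|\ge2),$$
as computed in [9, §5.3]. Define $\chi\colon\mathcal P\to\mathbb Z$ by $\chi(y_i)=l_i$. Then $H_2(Y)=\operatorname{Ker}\chi$. Each $y\in\mathcal P$ is a relative cycle with boundary $\chi(y)a\in H_1(M)$, and its pairing with $H_2(Y)$ is the product in $\mathcal P$.

The next lemma is a rooted version of the computation in [9, §5.2].

**6.2.1. Lemma.** *The lattice $\mathcal P$ has an orthonormal basis on which $\chi$ takes the value 3 exactly $\lfloor k/2\rfloor$ times and the value 1 otherwise.*

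*Proof.* Root the tree at $v_{k+1}$. Number the gaps between consecutive leaves $0,\dots,k$, so that gap $i$ lies between $v_i$ and $v_{i+1}$, with $v_0=v_{k+1}$.

A node $u$ borders three gaps $i<j<l$, and its two branches carry $j-i$ and $l-j$ leaves. Put
$$\varepsilon(u,i)=(-1)^{j-i-1},\qquad\varepsilon(u,j)=1,\qquad\varepsilon(u,l)=(-1)^{l-j-1},$$
and let $\varepsilon(u,\cdot)$ vanish on the other gaps. In the lattice having the nodes as an orthonormal basis, let $p_i=\sum_u\varepsilon(u,i)u$. Then $p_i^2=l_i-2$ for $1\le i\le k-1$.

Two gaps $i<j$ have a common node only if they border a common edge. The end of this edge nearer to the root, if it is a node, contributes $(-1)^{j-i-1}$ to $p_i\cdot p_j$. The other end, if it is a node, contributes $(-1)^{j-i}$. Hence $p_i\cdot p_{i+1}=1$, and all other products of distinct vectors vanish, except $p_0\cdot p_k$.

Thus $y_i\mapsto p_i$ is an isometric embedding. It is onto, because $p_j$ is the node with middle gap $j$ plus a combination of its descendants.

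The functional $\chi$ is the product with $p_0+\dots+p_k$. The coordinate of this vector at $u$ is 3 if both branches of $u$ carry an odd number of leaves, and it is $\pm1$ otherwise. By induction, the number of nodes of the first kind is $\lfloor k/2\rfloor$. It remains to change the signs of some basis vectors. ∎

### 6.3. Proof of Theorem 1.2.1

Since $s\ge17$, we have $k\ge33$. Let $m$ be the order of the group of $C\cup E$. We check the hypotheses of Theorem 4.1.2 for the curve $C\cup E$.

*The group of $F$.* By Lemma 6.2.1, $\chi$ is primitive, so the differences $n_i-n_j$ are coprime. The group of $B\smallsetminus F$ is generated by three meridians $\alpha_1,\alpha_2,\alpha_3$.

The elements $x_n=\sigma_1^n(\alpha_2)$ satisfy a two-term recursion, since the product of two consecutive ones is $\alpha_1\alpha_2$. The braid relations give $x_{n_i}=\alpha_3$ for $i\le k$. So every difference $n_i-n_j$ is a period of the sequence, and the sequence is constant, as in [9, §5.7]. Hence $\alpha_1=\alpha_2=\alpha_3$, and $F$ is a $\mathbb Z$-surface with $n=k-2$.

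*The lattices.* For any two trees, Lemma 6.2.1 gives an isometry $\mathcal P\to\mathcal P'$ respecting $\chi$. It restricts to an isometry $\mathcal T_F\to\mathcal T_{F'}$. As $\mathcal P$ is unimodular, it maps onto $\mathcal T_F^*$. The image of $y\in\mathcal P$ in $H_1(M)$ is $\chi(y)a$, and the class $a$ does not depend on the tree. Therefore the lattices match.

*Flexibility.* Put $r=k-1$. By Lemma 6.1.1, $L$ is the closure of $\Delta^{2r}\sigma_1^{-5r}\sigma_2$. It has at most two components, so $F$ has positive genus. The group of $L$ has three generators, so $\eta_L(\tau)\le2<n$.

Four band moves turn $L$ into the split union of $T(3,3r)$, the mirror image of $T(2,5r)$, and an unknot. One move removes $\sigma_2$, and three separate the two remaining factors.

Let $\zeta=e^{2\pi ix}$ with $0<x\le\frac13$. The formula of Subsection 2.2 gives
$$|\sigma_{T(3,3r)}(\zeta)+12rx|\le2,\qquad|\sigma_{T(2,5r)}(\zeta)+10rx|\le1.$$
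Hence $|\sigma_L(\zeta)+2rx|\le7$. For $x=1/d$ with $d\ge3$, we obtain
$$|\sigma_L(\zeta)|+\eta_L(\zeta)\le\tfrac23r+9<r-1=n,$$
because $r>30$. Thus $F$ is $m$-flexible, and Theorem 4.1.2 completes the proof. ∎
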